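\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand{\X}{\mathcal{X}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ord}{\mathcal{O}}
\DeclareMathOperator{\vspan}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Sharp convergence rates for the Generalized Empirical Interpolation Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph*{Abstract:}
Consider a compact subset $F$ of a Banach space, with Kolmogorov widths $d_n$, and let $E_n$ be the worst error on $F$ after $n$ steps of the Generalized Empirical Interpolation Method (GEIM). When the Lebesgue constants are $\ord(n^\zeta)$, we prove that $d_n=\ord(n^{-\alpha})$ implies $E_n=\ord(n^{-\alpha+1/2+2\zeta})$, and that $d_n=\ord(e^{-c_1n^\alpha})$ implies $E_n\le e^{-(c_1-o(1))n^\alpha}$ with the same constant $c_1$. Both rates are optimal. We then determine when the Lebesgue constant can be dispensed with. The classical Empirical Interpolation Method, and more generally GEIM with a norming dictionary, converges whenever $d_n=\ord(n^{-c\log_2n})$ with $c>1/8$, and it can diverge for every $c<1/8$. The same arguments show that the largest growth factor of Gaussian elimination with complete pivoting is $n^{(1/8+o(1))\log_2n}$.

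\section{Introduction}
Let $F$ be a compact subset of the unit ball of a real Banach space $\X$. The GEIM \cite{MM} selects greedily $n$ elements of $F$ and $n$ functionals from a dictionary $\Sigma\subset\X'$, and uses them to define an interpolation operator $\J_n$ of rank $n$. For continuous functions and point evaluations it reduces to the Empirical Interpolation Method (EIM) of \cite{BMNP}. We wish to compare its error with the Kolmogorov widths,
\[
E_n\coloneqq\max_{\varphi\in F}\|\varphi-\J_n\varphi\|,\qquad
d_n\coloneqq\inf_{\dim Y\le n}\ \max_{\varphi\in F}\dist(\varphi,Y).
\]

Building on the theory of reduced bases \cite{BCDDPW,DPW}, Maday, Mula and Turinici \cite{MMT} showed that polynomial and exponential decay pass from $d_n$ to $E_n$. Their bounds lose two or three powers of the Lebesgue constant $\Lambda_n\coloneqq\|\J_n\|$ and, in the exponential case, a fixed fraction of the exponent. Li \cite{Li} later obtained bounds in terms of entropy numbers, with two powers of the Lebesgue constant. Since $\Lambda_n$ may grow like $2^n$, these results yield convergence a priori only for very fast decay.

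The EIM is also a form of Gaussian elimination with complete pivoting. In that setting, Cortinovis, Kressner and Massei \cite{CKM} compared the error with the best one up to a factor of exponential order $4^n$. Recently Gilles \cite{Gilles} bounded the \emph{best} of the first $n$ errors by a geometric mean of singular values. This gives $\ord(n^{1/2-\alpha})$ for functions of H\"older smoothness $\alpha$, and turns a decay $e^{-c_1n}$ into $e^{-c_1n/2}$. The errors are not monotone, and their possible increase is measured by the maximal growth factor $g(n)$ of complete pivoting on $n\times n$ matrices. The best bounds known to us are
\begin{equation}\label{eq:knownGrowth}
n^{(1/16-o(1))\log_2n}\le g(n)\le n^{0.2079\log n+0.91}\approx n^{0.144\log_2n+0.91}.
\end{equation}
The first is due to Shah and Urschel \cite{SU}. The second, which improves Wilkinson's bound \cite{Wilkinson}, is due to Bisain, Edelman and Urschel \cite{BEU}.

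We obtain matching upper and lower bounds for $E_n$ in three regimes.
\begin{itemize}
\item If $d_n=\ord(n^{-\alpha})$ and $\Lambda_n=\ord(n^\zeta)$, then $E_n=\ord(n^{-\alpha+1/2+2\zeta})$. For the EIM, $2\zeta$ is replaced by $\zeta$.
\item If $d_n=\ord(e^{-c_1n^\alpha})$ with $0<\alpha<2$, then $E_n\le\exp(-c_1n^\alpha+\ord(n^{\alpha/2}\sqrt{\log n}))$, and even the order of the remainder is optimal. This holds for the EIM with no further hypothesis, and for GEIM when $\Lambda_n$ grows at most polynomially.
\item If $d_n=\ord(n^{-c\log_2n})$, the EIM satisfies $E_n\le n^{(1/8-c+o(1))\log_2n}$, whatever $\Lambda_n$ is. The constant $1/8$ is optimal, so no polynomial decay of the widths guarantees convergence.
\end{itemize}
To reach the last statement we improve both sides of \eqref{eq:knownGrowth} until they meet.

Section \ref{sec:method} describes the method. The upper bounds are derived in section \ref{sec:banach} for Banach spaces, where theorem \ref{th:main} is the main result, and in section \ref{sec:hilbert} for Hilbert spaces. Section \ref{sec:lower} contains the lower bounds. The two halves of the estimate of $g(n)$ are proved in the appendices.

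\section{The method and its stability parameters}\label{sec:method}
The dictionary $\Sigma$ consists of functionals of norm one that separate the points of $\vspan F$, and $\max_{\sigma\in\Sigma}|\sigma(\varphi)|$ is assumed to be attained for $\varphi\in\vspan F$. Fix $0<\eta\le1$, start from $\J_0=0$ and write $R_n\coloneqq\Id-\J_n$. As long as $E_n>0$, step $n$ selects $\varphi_n\in F$ and then $\sigma_n\in\Sigma$ such that
\begin{equation}\label{eq:greedy}
\|r_n\|\ge\eta E_n,\qquad|\sigma_n(r_n)|=\max_{\sigma\in\Sigma}|\sigma(r_n)|,\qquad\text{where }r_n\coloneqq R_n\varphi_n .
\end{equation}
The new basis function is $q_n\coloneqq r_n/\sigma_n(r_n)$, and $\J_{n+1}$ is the projection onto $X_{n+1}\coloneqq\vspan\{\varphi_0,\dots,\varphi_n\}$ that preserves the values of $\sigma_0,\dots,\sigma_n$. Our theorems use the second condition in \eqref{eq:greedy} only through $\sigma_n(r_n)\ne0$. They therefore also cover the search over finite subsets of $\Sigma$ considered in \cite{MMT}.

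Let $E_n^*\coloneqq\min_{k\le n}E_k$. Since $R_n=R_nR_k$ for $k\le n$,
\begin{equation}\label{eq:lebesgue}
E_n\le(1+\Lambda_n)E_n^* .
\end{equation}
We measure how well the selected functionals detect the residual $r_k$ by
\[
\kappa_k\coloneqq\min\big\{\|\lambda\|_{\X'}:\ \lambda\in\vspan\{\sigma_0,\dots,\sigma_k\},\ \lambda(r_k)=\|r_k\|\big\},
\]
and we set $G_0=M_0=1$ and
\[
G_n\coloneqq\Big(\prod_{k<n}\frac{\kappa_k}\eta\Big)^{1/(n+1)}\le M_n\coloneqq\max_{k<n}\frac{\kappa_k}\eta .
\]

\begin{lemma}\label{lem:kappa}
For every $k$, $1\le\kappa_k\le\min\{\|q_k\|,\Lambda_{k+1}\}$.
\end{lemma}
\begin{proof}
The lower bound is clear. A multiple of $\sigma_k$ gives $\kappa_k\le\|q_k\|$. If $\|\mu\|_{\X'}=1$ and $\mu(r_k)=\|r_k\|$, then $\lambda=\mu\circ\J_{k+1}$ is admissible and has norm at most $\Lambda_{k+1}$.
\end{proof}

Thus $\Lambda_n=\ord(n^\zeta)$ implies $M_n=\ord(n^\zeta)$. The dictionary is called \emph{norming} if $\max_{\sigma\in\Sigma}|\sigma(\varphi)|\ge\theta\|\varphi\|$ on $\vspan F$ for some $\theta>0$. In that case \eqref{eq:greedy} gives $M_n\le1/(\eta\theta)$, however large $\Lambda_n$ is. The EIM has $\theta=1$.

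\section{Convergence rates in a Banach space}\label{sec:banach}
\subsection{Notations and a preliminary factorization}
Throughout, $\log$ is the natural logarithm, $s_1(A)\ge s_2(A)\ge\dots$ are the singular values of $A$, and
\[
\Gamma(n)\coloneqq n^{\frac18\log_2n}=\exp\Big(\frac{\log^2n}{8\log2}\Big).
\]
Fix $n$ with $E_n>0$ and put $N=n+1$. None of $E_0,\dots,E_n,G_n,M_n$ depends on $\varphi_n$, so we may assume $\|r_n\|=E_n$. For $k<n$ choose $\lambda_k\in\vspan\{\sigma_0,\dots,\sigma_k\}$ of norm one with $\lambda_k(r_k)=\|r_k\|/\kappa_k$. Choose any $\lambda_n$ of norm one with $\lambda_n(r_n)=E_n$. The numbers $p_k\coloneqq\lambda_k(r_k)$ satisfy
\begin{equation}\label{eq:pivots}
\frac{E_k}{M_n}\le p_k\le E_k,\qquad\prod_{k=0}^n\frac{p_k}{E_k}\ge G_n^{-N}.
\end{equation}
We work with the matrices $A^{(k)}\coloneqq(\lambda_i(R_k\varphi_l))_{k\le i,l\le n}$, whose entries are bounded by $E_k$ in modulus.

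\begin{lemma}\label{lem:LDU}
\begin{itemize}
\item[i)] For $k\le n$, $\det A^{(k)}=p_k\cdots p_n$.
\item[ii)] $A^{(0)}=LDU$, where $D$ is diagonal with entries at least $E_n^*$, and $L$, $U$ are triangular with entries in $[-1,1]$ and determinants at least $G_n^{-N}$.
\item[iii)] For $0\le m\le n$, $\sum_{i>m}s_i(A^{(0)})^2\le N^2d_m^2$.
\end{itemize}
\end{lemma}
\begin{proof}
For $t<n$ and $f\in\X$, the vector $R_tf-R_{t+1}f$ belongs to $X_{t+1}\cap\ker\J_t=\R r_t$. Since $\lambda_t\circ R_{t+1}=0$, it equals $\lambda_t(R_tf)r_t/p_t$. Moreover $R_l\varphi_l=r_l$, and $R_t\varphi_l=0$ for $t>l$. Hence
\[
R_k\varphi_l=\sum_{t=k}^n\frac{\lambda_t(R_t\varphi_l)}{p_t}\,r_t,\qquad k\le l\le n.
\]
Put $L_{it}=\lambda_i(r_t)/E_t$, $D_{tt}=E_t^2/p_t$ and $U_{tl}=\lambda_t(R_t\varphi_l)/E_t$. Then $L$ is lower triangular, $U$ is upper triangular, both have diagonal entries $p_t/E_t$, and $A^{(k)}_{il}=\sum_{t\ge k}L_{it}D_{tt}U_{tl}$. With \eqref{eq:pivots}, this gives i) and ii).

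If $y_0,\dots,y_n$ lie in a space of dimension $m$, the matrix $(\lambda_i(y_l))$ has rank at most $m$, and it differs from $A^{(0)}$ by at most $\max_l\|\varphi_l-y_l\|$ in each entry. The Eckart--Young theorem for the Frobenius norm gives iii).
\end{proof}

\subsection{Earlier rates and main strategy}
The estimates to be improved are the following.

\begin{lemma}[Section 4.4 of \cite{MMT}]\label{lem:MMT}
Let $(\Lambda_n)$ be nondecreasing. If $d_n=\ord(n^{-\alpha})$, then $E_n=\ord(\Lambda_n^3n^{1-\alpha})$. If also $\Lambda_n=\ord(n^\zeta)$, then $E_n=\ord(n^{-\alpha+1/2+2\zeta+\varepsilon})$ for each $\varepsilon>0$. If $d_n=\ord(e^{-c_1n^\alpha})$, then $E_n=\ord(\Lambda_n^2\sqrt n\,e^{-c_2n^\alpha})$ with $c_2=2^{-1-2\alpha}c_1$.
\end{lemma}

They are obtained by viewing GEIM as a weak greedy algorithm with parameters $\eta/(1+\Lambda_n)$. We proceed instead in two steps, neither of which involves $\Lambda_n$. We first compare $E_n^*$ with the widths, and then we bound the ratio $E_n/E_n^*$.

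\subsection{Bounds for the sequence $(E_n^*)$}
We need to know that a triangular matrix cannot have many very small singular values. The reason is that its large minors have a band structure.

\begin{lemma}\label{lem:triangular}
Let $T$ be an $N\times N$ triangular matrix with entries in $[-1,1]$, let $0\le m<N$ and $j=N-m$. Then $s_1(T)\cdots s_m(T)\le2^N(4\sqrt j)^m$.
\end{lemma}
\begin{proof}
We claim that an $a\times a$ matrix $S$ with entries in $[-1,1]$, and with $S_{uv}=0$ for $v>u+j$, satisfies $|\det S|\le(4\sqrt j)^a$. For $a\le j$ this follows from Hadamard's inequality. For $a>j$, use the Laplace expansion along the first $j$ rows. These rows vanish outside the first $2j$ columns, so there are at most $\binom{2j}j\le4^j$ nonzero terms. Each is a minor of order $j$, bounded by $j^{j/2}$, times the complementary minor. Row $u$ and column $v>j$ of the complementary matrix are row $u+j$ and column $v+j$ of $S$, so that matrix satisfies the same hypothesis. The claim follows by induction.

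We may take $T$ lower triangular. If $i_1<\dots<i_m$ and $k_1<\dots<k_m$ are row and column indices in $\{1,\dots,N\}$, then $i_u\le u+j$ and $k_v\ge v$. The claim thus applies to every $m\times m$ submatrix of $T$. Finally $s_1\cdots s_m$ is the norm of the exterior power $\wedge^mT$, a matrix of order $\binom Nm\le2^N$ whose entries are these minors.
\end{proof}

\begin{theorem}\label{th:best}
Let $N=n+1$. Then
\begin{equation}\label{eq:mean}
E_n^*\le\Big(\prod_{k=0}^nE_k\Big)^{1/N}\le G_n\sqrt{2eN}\,\Big(\prod_{i=1}^Nd_{\lfloor i/2\rfloor}\Big)^{1/N}.
\end{equation}
Moreover, for every $0\le m\le n$ and $j=N-m$,
\begin{equation}\label{eq:direct}
E_n^*\le j^{-1/2}\,\big(128\,j\,G_n^2\big)^{N/j}\,d_m .
\end{equation}
\end{theorem}
\begin{proof}
Lemma \ref{lem:LDU} iii) with $m=\lfloor i/2\rfloor$ gives $s_i(A^{(0)})\le N\sqrt{2/i}\,d_{\lfloor i/2\rfloor}$. By \eqref{eq:pivots}, $\prod_kE_k\le G_n^N\det A^{(0)}$. Since $N!\ge(N/e)^N$, we obtain \eqref{eq:mean}.

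For an invertible matrix $T$ of order $N$, let $\pi(T)\coloneqq\prod_{i>m}s_i(T)=\|\wedge^jT^{-1}\|^{-1}$. The second expression shows that $\pi(A^{(0)})\ge\pi(L)\pi(D)\pi(U)$. We have $\pi(D)\ge(E_n^*)^j$, and lemma \ref{lem:triangular} shows that $\pi(L)$ and $\pi(U)$ are at least $(2G_n)^{-N}(4\sqrt j)^{-m}$. On the other hand, lemma \ref{lem:LDU} iii) and the arithmetic--geometric mean inequality give $\pi(A^{(0)})\le(Nd_m/\sqrt j)^j$. Therefore
\[
E_n^*\le\frac N{\sqrt j}\,(4G_n^2)^{N/j}(16j)^{m/j}d_m=\frac N{16j}\,j^{-1/2}(64jG_n^2)^{N/j}d_m,
\]
and \eqref{eq:direct} follows from $N/j\le2^{N/j}$.
\end{proof}

Inequality \eqref{eq:mean} follows the determinant method of \cite{DPW,Gilles}. It is a version for widths of the geometric-mean bound in \cite{Gilles}, where an extension to widths is announced. A geometric mean necessarily loses part of an exponential rate, and \eqref{eq:direct} is what avoids this loss. For $m=n$ it has an exponential factor, as in \cite{BCDDPW,CKM}, but the factor is polynomial in $n$ and $G_n$ as soon as $m\le(1-\varepsilon)n$.

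The proof also applies to the weak greedy algorithm of \cite{DPW}, defined by $\dist(\varphi_k,X_k)\ge\gamma\tau_k$ with $\tau_k=\max_{\varphi\in F}\dist(\varphi,X_k)$. Take $\lambda_k$ of norm one, vanishing on $X_k$, with $\lambda_k(\varphi_k)=\dist(\varphi_k,X_k)$. Then $(\lambda_k(\varphi_l))=\diag(\tau_k)\,U$, where $U$ is triangular with entries in $[-1,1]$ and $\det U\ge\gamma^N$. It follows that $\tau_n\le(16\sqrt j/\gamma)^{N/j}d_m$, and that $d_n=\ord(n^{-\alpha})$ implies $\tau_n=\ord(n^{1/2-\alpha})$. For general Banach spaces this removes the logarithmic factors of \cite{Woj,Nguyen}.

\subsection{Growth of the error}
For $1\le t\le N$, put $x_t\coloneqq\log E_{N-t}$ and $\bar x_t\coloneqq(x_1+\dots+x_t)/t$. The next lemma is Wilkinson's argument \cite{Wilkinson} in our setting.

\begin{lemma}\label{lem:wilkinson}
For $k\le n$ and $T=n-k+1$, we have $E_n\le(M_n\sqrt T)^{2+\log T}E_k$.
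\end{lemma}
\begin{proof}
Let $b_t=\log(M_n\sqrt t)$. Hadamard's inequality for $A^{(N-t)}$, lemma \ref{lem:LDU} i) and \eqref{eq:pivots} give the first of the inequalities
\begin{equation}\label{eq:wilkinson}
\bar x_t\le x_t+b_t,\qquad\bar x_{t-1}\le\bar x_t+\frac{b_t}{t-1}\quad(t\ge2).
\end{equation}
The second follows because $(t-1)\bar x_{t-1}=t\bar x_t-x_t$. Summing, $x_1\le x_T+b_T+\sum_{t=2}^Tb_t/(t-1)\le x_T+(2+\log T)b_T$.
\end{proof}

For bounded $M_n$, the exact leading term is given by the following result.

\begin{theorem}\label{th:growth}
If $M_n\le M$ and $n\ge3$, then $E_n\le\Gamma(n)\,n^{C\log\log n}E_n^*$, where $C$ depends only on $M$.
\end{theorem}
\begin{proof}
The proof is given in appendix \ref{app:upper}.
\end{proof}

\subsection{Rates for the interpolation error}
\begin{theorem}\label{th:main}
Let $C_0\ge1$ and $\alpha,c_1>0$.
\begin{itemize}
\item[i)] If $d_n\le C_0n^{-\alpha}$ for $n\ge1$, then, with $C=C(\alpha)$,
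\[
E_n^*\le CC_0\,G_n\,n^{1/2-\alpha},\qquad E_n\le CC_0\,(1+\Lambda_n)\,G_n\,n^{1/2-\alpha}.
\]
\item[ii)] If $d_n\le C_0e^{-c_1n^\alpha}$ for $n\ge1$, then, with $\omega_n=\log(2nM_n)$ and $C=C(\alpha,c_1)$,
\[
E_n\le C_0\exp\big(-c_1n^\alpha+Cn^{\alpha/2}\sqrt{\omega_n}+C\omega_n\log(2n)\big).
\]
\item[iii)] If $M_n\le M$ and $n\ge3$, then, with $C=C(M)$,
\[
E_n\le\Gamma(n)\,n^{C\log\log n}\,d_{\lfloor n/2\rfloor}\qquad\text{and}\qquad E_n\le e^{Cn}d_n .
\]
\end{itemize}
\end{theorem}
\begin{proof}
i) Since $d_0\le1$, we have $d_{\lfloor i/2\rfloor}\le C_0(i/3)^{-\alpha}$ for all $i\ge1$. The last geometric mean in \eqref{eq:mean} is thus at most $C_0(3e/N)^\alpha$. We conclude with \eqref{eq:lebesgue}.

ii) For $m=N-j$ we have $m^\alpha\ge n^\alpha-\max\{1,\alpha\}(j-1)n^{\alpha-1}$. Hence \eqref{eq:direct} gives
\[
\log(E_n^*/C_0)\le-c_1n^\alpha+C\big((j-1)n^{\alpha-1}+n\omega_n/j\big),\qquad1\le j\le N.
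\]
For $j=\min\{N,\lceil n^{1-\alpha/2}\sqrt{\omega_n}\rceil\}$ the bracket is at most $2n^{\alpha/2}\sqrt{\omega_n}+\omega_n$. By lemma \ref{lem:wilkinson}, $\log(E_n/E_n^*)\le C\omega_n\log(2n)$.

iii) Combine theorem \ref{th:growth} with \eqref{eq:direct}, first for $m=\lfloor n/2\rfloor$, where $N/j\le2$, and then for $m=n$.
\end{proof}

Lemma \ref{lem:kappa} turns this into the following statements, to be compared with lemma \ref{lem:MMT}.

\begin{corollary}\label{cor:general}
Let the dictionary be arbitrary and $\Lambda_n=\ord(n^\zeta)$. If $d_n=\ord(n^{-\alpha})$, then $E_n=\ord(n^{-\alpha+1/2+2\zeta})$. If $d_n=\ord(e^{-c_1n^\alpha})$, then
\begin{equation}\label{eq:exp}
E_n\le\exp\big(-c_1n^\alpha+\ord(n^{\alpha/2}\sqrt{\log n})\big).
\end{equation}
\end{corollary}

\begin{corollary}\label{cor:norming}
Let the dictionary be norming, as it is for the EIM.
\begin{itemize}
\item[i)] If $d_n=\ord(n^{-\alpha})$, then $E_n^*=\ord(n^{1/2-\alpha})$ and $E_n=\ord(\Lambda_nn^{1/2-\alpha})$.
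\item[ii)] If $d_n=\ord(e^{-c_1n^\alpha})$, then \eqref{eq:exp} holds. For $\alpha\ge2$ it holds with the remainder $\ord(n)$.
\item[iii)] If $d_n=\ord(n^{-c\log_2n})$, then $E_n\le n^{(1/8-c+o(1))\log_2n}$. In particular $E_n\to0$ if $c>1/8$.
\end{itemize}
\end{corollary}

\section{Convergence rates in a Hilbert space}\label{sec:hilbert}
In a Hilbert space, \cite{MMT} gives $E_n=\ord(\Lambda_n^3n^{-\alpha})$ for nondecreasing $(\Lambda_n)$, and the entropy bound of \cite{Li} already has a quadratic dependence on the Lebesgue constants. For norming dictionaries, the next theorem needs one Lebesgue constant, or none at the price of a fixed power of $n$.

\begin{theorem}\label{th:hilbert}
Let $\X$ be a Hilbert space and $d_n\le C_0n^{-\alpha}$ for $n\ge1$, with $C_0\ge1$. Then, with $C=C(\alpha)$,
\[
E_n^*\le CC_0\,G_n\,n^{-\alpha},\qquad E_n\le CC_0\,G_n\min\{1+\Lambda_n,\ M_nn^{\log M_n}\}\,n^{-\alpha}.
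\]
\end{theorem}
\begin{proof}
Let $\Phi_k$ be the square matrix whose columns are the vectors $R_k\varphi_l$, $k\le l\le n$, in an orthonormal basis of their span. Then $A^{(k)}=\Psi_k\Phi_k$, where the rows of $\Psi_k$ have norm at most one. By Hadamard's inequality, $\det A^{(k)}\le|\det\Phi_k|\le E_k^{N-k}$.

The Eckart--Young theorem gives $\sum_{i>m}s_i(\Phi_0)^2\le Nd_m^2$. Hence \eqref{eq:mean} holds without the factor $\sqrt N$, and $e^{\bar x_N}\le CC_0G_nn^{-\alpha}$. This bounds $E_n^*$ and, through \eqref{eq:lebesgue}, gives the first bound on $E_n$. Furthermore \eqref{eq:wilkinson} now holds with $b_t=\log M_n$, so that $x_1\le\bar x_N+(1+\log n)\log M_n$.
\end{proof}

\section{Optimality of the rates}\label{sec:lower}
In each example, $F$ consists of $0$ and a null sequence in $c_0$ or $\ell_2$. Unless otherwise stated, $\eta=1$ and ties in \eqref{eq:greedy} are resolved in favour of the smallest index. By the EIM in $c_0$ we mean that $\Sigma$ is the set of coordinate functionals. Such an example transfers to $\mathcal C[0,1]$ if the unit vectors $e_i$ are replaced by hat functions with disjoint supports: $E_n$ and $\Lambda_n$ are unchanged and the widths do not increase.

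\subsection{The threshold of convergence}
A matrix is \emph{completely pivoted} if, at each step of Gaussian elimination without exchanges, the pivot is an entry of largest modulus of the current Schur complement. The growth factor $g(n)$ is the supremum, over invertible real completely pivoted matrices of order $n$, of the largest pivot divided by the first one, in modulus.

Let the EIM act on the columns of such a matrix, and let $\mathcal L$ be its unit lower triangular factor. The residuals at step $k$ are the columns of the $k$-th Schur complement, padded with zeros. Thus $E_k$ is the modulus of the pivot and $M_k=1$. Moreover $\J_k=\mathcal LP_k\mathcal L^{-1}$, where $P_k$ keeps the first $k$ coordinates. As $\mathcal L$ has entries in $[-1,1]$, we have $\Lambda_k\le n\|\mathcal L^{-1}\|_2$.

\begin{theorem}\label{th:matrices}
There is a constant $C_*$ such that, for every $n\ge3$, some completely pivoted matrix $B_n$ of order $n$ has the following properties. Its first pivot is $1$, all its pivots are at least $1$, and the last one is at least $\Gamma(n)n^{-C_*\log\log n}$. Its unit lower triangular factor satisfies $\|\mathcal L_n^{-1}\|_2\le\Gamma(n)n^{C_*}$.
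\end{theorem}
\begin{proof}
The construction is given in appendix \ref{app:lower}.
\end{proof}

\begin{corollary}\label{cor:threshold}
\begin{itemize}
\item[i)] $g(n)=n^{\frac18\log_2n+\ord(\log\log n)}$.
\item[ii)] For every $c>0$ there is $F\subset c_0$ with $d_n\le n^{-c\log_2n}$ for which the EIM has $E_n\ge n^{(1/8-c-o(1))\log_2n}$ along a subsequence. In particular $(E_n)$ is unbounded if $c<1/8$.
\end{itemize}
\end{corollary}
\begin{proof}
Part i) combines theorems \ref{th:growth} and \ref{th:matrices}. For ii), take the columns of the block diagonal matrix with blocks $t_\nu B_{2^\nu}$, $\nu\ge2$, where $t_\nu=2^{-c(\nu+1)^2}$. The blocks before the $\nu$-th have total dimension less than $2^\nu$. Hence $d_n\le t_\nu\le n^{-c\log_2n}$ for $2^\nu\le n<2^{\nu+1}$, and $d_n\le t_2$ for $n<4$. All pivots of block $\nu$ are at least $t_\nu$, so the EIM treats the blocks one after the other. At the last step of block $\nu$ we have $n\asymp2^\nu$, and $E_n$ is $t_\nu$ times the last pivot of $B_{2^\nu}$.
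\end{proof}

\subsection{Polynomial decay}
We use the bound of Garnaev and Gluskin \cite{GG}: the $k$-width in $\ell_\infty^D$ of the Euclidean unit ball of $\R^D$ is at most $C(k+1)^{-1/2}\log^{1/2}(2+D/(k+1))$. It has the following standard consequence.

\begin{lemma}\label{lem:widths}
Let $\beta>0$. Suppose that the coordinates are partitioned into classes $I_u$, $u\ge0$, with $|I_u|\le C2^u$, and that $\|\varphi|_{I_u}\|_2\le C2^{-u\beta}$ for all $\varphi\in F$. Then $d_n=\ord(n^{-\beta})$ in $\ell_2$ and $d_n=\ord(n^{-\beta-1/2})$ in $c_0$.
\end{lemma}
\begin{proof}
The coordinates in $I_0,\dots,I_\nu$ span a space of dimension $\ord(2^\nu)$ with error $\ord(2^{-\nu\beta})$ in $\ell_2$. In $c_0$, add for each $u>\nu$ a subspace of $\R^{I_u}$ of dimension at most $\lfloor2^{\nu-\beta(u-\nu)}\rfloor$ given by \cite{GG}. The total dimension is still $\ord(2^\nu)$. The uniform error on $I_u$ is at most $C2^{-u\beta}\sqrt{u-\nu}\;2^{-\nu/2+\beta(u-\nu)/2}\le C'2^{-\nu(\beta+1/2)}$.
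\end{proof}

The loss of $\sqrt n$ is known to be necessary for reduced bases, by a diagonal example in \cite{DPW} that we reuse in ii) below. We show that the powers of the Lebesgue constant are needed in addition to it.

\begin{theorem}\label{th:lowerPoly}
\begin{itemize}
\item[i)] Let $(\X,s)=(c_0,1/2)$ or $(\ell_2,0)$, and $0<\zeta<\alpha-s$. There are $F$ and $\Sigma$ with $d_n=\ord(n^{-\alpha})$, $\Lambda_n=\ord(n^\zeta)$ and $E_n\gtrsim n^{-\alpha+s+2\zeta}$ along a subsequence.
\item[ii)] Let $\alpha>1/2$ and $\zeta>0$. There is $F\subset c_0$ with $d_n=\ord(n^{-\alpha})$ for which the EIM has $\Lambda_n=\ord(n^\zeta)$, $E_n^*\gtrsim n^{1/2-\alpha}$, and $E_n\ge n^{-\alpha+1/2+\zeta-o(1)}$ along a subsequence.
\item[iii)] Let $\alpha>0$ and $M>1$. In $\ell_2$ there is a run of GEIM with $\eta=M^{-1/2}$, $d_n=\ord(n^{-\alpha})$, $M_n\le M$ and $E_n\gtrsim n^{-\alpha+\frac12\log_2M}$ along a subsequence.
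\end{itemize}
\end{theorem}
\begin{proof}
i) Let $\beta=\alpha-s$. We use disjoint blocks of coordinates indexed by $\nu\ge1$, and write $K=2^{\zeta\nu}$. A dyadic subinterval $J$ of $\{1,\dots,2^\nu\}$ has level $l(J)$ if $|J|=2^{\nu-l(J)}$. Block $\nu$ has one unit vector $e_J$ for each $J$ with $l(J)<\nu$, and three more, $e_*,e',e''$, to which we give level $0$. Let $h_J$ be $1$ on the left half of $J$ and $-1$ on its right half. Define
\[
v_i=\theta_\nu\Big(e_*+\sum_{J\ni i,\ l(J)<\nu}2^{-\zeta l(J)}h_J(i)\,e_J\Big),\qquad1\le i\le2^\nu,
\]
where $\theta_\nu\asymp1$ is chosen so that all $\|v_i\|=1$.

Let $x=\sum a_iv_i$ and $a(J)=\sum_{i\in J}a_i$. The total sum of the $a_i$ is at most $\|x\|/\theta_\nu$ in modulus, and the sums over the two halves of $J$ differ by at most $2^{\zeta l(J)}\|x\|/\theta_\nu$. By induction on the level, $|a(J)|\le2^{\zeta l(J)}\|x\|/\theta_\nu$ for every dyadic $J$. In particular the $v_i$ are independent. An arbitrary interval is a disjoint union of at most two dyadic intervals per level, so the sum of the $a_i$ over it is $\ord(K\|x\|)$. Now pass from $x$ to $\sum_{i\le k}a_iv_i$. Each coordinate is kept or set to zero, except for $e_*$ and at most one $e_J$ per level $l$, where the new value is $\ord(2^{-\zeta l}K\|x\|)$. It follows that the partial sum projections of the basis
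\[
v_1,\ \dots,\ v_{2^\nu},\ e',\ e''-Ke'
\]
of the block have norm $\ord(K)$.

Let $\Sigma$ consist of the normalized biorthogonal functionals of these bases. Let $F$ contain, block after block, the vectors $t_\nu v_1,\dots,t_\nu v_{2^\nu},t_\nu e',t_\nu e''$ with $t_\nu=2^{-\nu(\beta-\zeta)}$. GEIM selects them in this order. Each residual $r_n$ is a multiple of the next basis vector, so $\sigma_n$ is the corresponding biorthogonal functional and the $\J_n$ are the partial sum projections. Hence $\Lambda_n=\ord(n^\zeta)$. At the last step of block $\nu$ we have $n\asymp2^\nu$ and $E_n\ge t_\nu K=2^{\nu(2\zeta-\beta)}$.

A coordinate of level $l$ in block $\nu$ is bounded on $F$ by $t_\nu2^{-\zeta l}=2^{-\beta y}$, where $y=l+(\nu-l)(1-\zeta/\beta)$. Put it in the class $u=\lfloor y\rfloor$. Given $u$ and $l\le u$, there are $\ord(1)$ possible values of $\nu$, so $|I_u|=\ord(2^u)$. Given $u$ and $\nu$, there are $\ord(1)$ possible values of $l$, so each element of $F$ has $\ord(1)$ nonzero coordinates in $I_u$. Lemma \ref{lem:widths} gives $d_n=\ord(n^{-\alpha})$.

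ii) Let $\beta=\alpha-1/2$. For large $\nu$, let $m_\nu$ be the largest $m$ with $\Gamma(m)m^{C_*+1}\le2^{\zeta\nu}$. Then $\log m_\nu=\ord(\sqrt\nu)$, and the last pivot of $B_{m_\nu}$ is at least $2^{\nu(\zeta-o(1))}$. Take the columns of the block diagonal matrix with blocks $2^{-\nu\beta}\diag(\Id_{2^\nu},B_{m_\nu})$. The EIM treats these blocks in order, which gives the assertions on $\Lambda_n$, $E_n^*$ and $E_n$. Lemma \ref{lem:widths} applies when the coordinates of $\Id_{2^\nu}$ are put in class $\nu$ and those of $B_{m_\nu}$ in class $\lfloor\nu/2\rfloor$.

iii) Block $\nu$ of $F$ consists of the vectors $2^{-\nu\alpha}e_i$ with $2^\nu\le i<2^{\nu+1}$, so $d_n=\ord(n^{-\alpha})$. Let $K=\sqrt{M-1}$. Suppose that the remaining residuals of the current block are orthogonal and have a common norm $a$. Group them in pairs $(u,v)$. For each pair in turn, select the element with residual $u$ and the normalized functional proportional to $\langle u+Kv,\cdot\rangle$. This replaces $v$ by $v-Ku$, which has norm $a\sqrt M$, and leaves the other pairs unchanged. These choices satisfy $\|r_k\|\ge\eta E_k$ and $\kappa_k\le\sqrt M$. After $\nu$ such rounds one residual remains, of norm $2^{-\nu\alpha}M^{\nu/2}$. Remove it with its norming functional and pass to the next block.

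Finally, let $\Sigma$ consist of the normalized functionals $\sigma_k\circ R_k$. They are biorthogonal to the $r_k$ up to scaling, so \eqref{eq:greedy} selects them. They define the same $\J_n$ and $\kappa_n$.
\end{proof}

\subsection{Exponential decay}
The remainder in corollary \ref{cor:norming} ii) has the right order for every $\alpha$. Our example is a block version of the triangular examples used for $m=n$ in \cite{BCDDPW}.

\begin{theorem}\label{th:lowerExp}
Let $\alpha,c_1>0$, let $\X=c_0$ or $\ell_2$, and let $\Sigma$ be the set of coordinate functionals. There are $F$ and $c>0$ with $d_n\le e^{-c_1n^\alpha}$ and $\Lambda_n=M_n=1$ such that, for infinitely many $n$,
\[
\log E_n\ge-c_1n^\alpha+\begin{cases}c\,n^{\alpha/2}\sqrt{\log n}&\text{if }\alpha<2,\\ c\,n&\text{if }\alpha\ge2.\end{cases}
\]
\end{theorem}
\begin{proof}
Let $a_k=e^{-c_1k^\alpha}$ for $k\ge0$. For each large power of two $N$, choose $\varepsilon>0$ with $\varepsilon^2\asymp\min\{1,N^{\alpha-1}\}$ such that $\varepsilon^2a_k^2\le a_k^2-a_{k+1}^2$ for $N/2\le k<N$. Choose a power of two $h$ and put $\rho=\varepsilon\sqrt h$, as follows. If $\alpha<2$, take $h\asymp N^{1-\alpha/2}\sqrt{\log N}$, so that $\log\rho\asymp\log N$. If $\alpha\ge2$, take a constant $h$ such that $\rho\ge2$.

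Split $[N/2,N)$ into consecutive groups $I_0,\dots,I_K$ of $h$ indices, and let $H$ be a Hadamard matrix of order $h$. Let $U$ be the infinite identity matrix plus the blocks $\varepsilon H$ in the positions $I_{b-1}\times I_b$, for $1\le b\le K$ and all these $N$. Put $w_k=a_k$, except that $w_k=\min\{a_{N-h},\rho^Ka_k\}$ on each $I_K$. This sequence is nonincreasing. The elements of $F$ are $\varphi_l=(w_iU_{il})_{i\ge0}$. For $k\le l$,
\[
\sum_{i\ge k}w_i^2U_{il}^2\le w_l^2+\sum_{k\le i<l}(w_i^2-w_{i+1}^2)=w_k^2 .
\]
In both spaces the algorithm therefore selects the $\varphi_k$ in order, with $\J_k=P_k$, $r_k=w_ke_k$ and $E_k=w_k$. In particular $d_k\le a_k$ outside the groups $I_K$.

For $k\in I_K$, let $V$ be spanned by the $\varphi_l$ with $l<N$, $l\notin I_0$, and by the $e_i$ with $N-h\le i<k$. Then $\dim V\le k$. Write $Z_b$ for the row of vectors $(w_ie_i)_{i\in I_b}$. Modulo $V$ we have $Z_b+\varepsilon Z_{b-1}H\equiv0$ for $1\le b\le K$, hence $(\varphi_l)_{l\in I_0}=Z_0\equiv Z_K(-\varepsilon H)^{-K}$. Since $\varepsilon H/\rho$ is orthogonal, $\dist(\varphi_l,V)\le\rho^{-K}w_k\le a_k$ for $l\in I_0$. For $l\ge N$ we have $\|\varphi_l\|\le a_N$. So $d_k\le a_k$ here too. Finally
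\[
\log(E_{N-1}/a_{N-1})=\min\{\log(a_{N-h}/a_{N-1}),\,K\log\rho\}\gtrsim\min\{hN^{\alpha-1},\,(N/h)\log\rho\},
\]
which has the stated order.
\end{proof}

\section{Final remarks}
If the Lebesgue constants grow at most linearly, the decay $d_n=\ord(n^{-\alpha})$ ensures the convergence of GEIM exactly when $\alpha>5/2$ in Banach spaces, and exactly when $\alpha>2$ in Hilbert spaces. With no information on them, the $n$-th iterate of the EIM needs widths that decay about as fast as $n^{-\frac18\log_2n}$, whereas the best of its first $n$ iterates converges as soon as $\alpha>1/2$. This supports stopping the algorithm at a prescribed tolerance rather than at a prescribed dimension. The divergent examples are asymptotic and involve very large matrices.

Two points are left open. We do not decide the endpoint $c=1/8$, which depends on the second-order term of $\log g(n)$. In Hilbert spaces with $M_n\le M$, the worst loss in the polynomial exponent lies between $\frac12\log_2M\approx0.72\log M$ and $\log M$, and we do not know its exact value.

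\appendix
\section{Proof of Theorem \ref{th:growth}}\label{app:upper}
Residuals that are $v$ steps apart differ by a term of rank $v$. This fact was used in \cite{BEU} to sharpen Hadamard's inequality. Here we use it for all $v$ simultaneously.

Let $2t\le N$, $k=N-t$ and $S=A^{(k)}$, which has order $t$. Put $w=(2+\log(2t))\log(M\sqrt{2t})$. Lemma \ref{lem:wilkinson}, applied with $k$ in place of $n$, gives
\begin{equation}\label{eq:apriori}
x_t-x_{t+v}=\log(E_k/E_{k-v})\le w,\qquad0\le v\le t.
\end{equation}
For $0\le v<t$, let $V_v\subset\R^t$ be spanned by the vectors $(\lambda_i(r_s))_{k\le i\le n}$ with $k-v\le s<k$. These spaces are nested and $\dim V_v\le v$. Hence there is an orthonormal basis $u_0,\dots,u_{t-1}$ of $\R^t$ with $V_v\subset\vspan\{u_0,\dots,u_{v-1}\}$ for all $v$.

Since $R_k\varphi_l-R_{k-v}\varphi_l\in\vspan\{r_{k-v},\dots,r_{k-1}\}$, every column of $S$ is at Euclidean distance at most $\sqrt t\,E_{k-v}$ from $V_v$. With $z_i=\|S^Tu_i\|_2^2$ this gives $\sum_{i\ge v}z_i\le t^2E_{k-v}^2$. The left side is nonincreasing in $v$, so
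\[
\sum_{i\ge v}z_i\le t^2\varepsilon_v^2,\qquad\varepsilon_v\coloneqq\min_{0\le v'\le v}E_{k-v'} .
\]
We sum by parts, with $\varepsilon_{-1}^{-2}\coloneqq0$, and use $1-y\le-\log y$ and \eqref{eq:apriori}:
\[
\sum_{i=0}^{t-1}\frac{z_i}{\varepsilon_i^2}
=\sum_{v=0}^{t-1}(\varepsilon_v^{-2}-\varepsilon_{v-1}^{-2})\sum_{i\ge v}z_i
\le t^2\Big(1+\sum_{v=1}^{t-1}\Big(1-\frac{\varepsilon_v^2}{\varepsilon_{v-1}^2}\Big)\Big)\le t^2(1+2w).
\]
Hadamard's inequality and the arithmetic--geometric mean inequality now yield
\[
(\det S)^2\le\prod_{i=0}^{t-1}z_i\le\big(t(1+2w)\big)^t\prod_{v=0}^{t-1}E_{k-v}^2 .
\]
By lemma \ref{lem:LDU} i) and \eqref{eq:pivots}, $\log\det S\ge t\bar x_t-t\log M$. By \eqref{eq:apriori},
\[
\sum_{v=0}^{t-1}x_{t+v}\le w+\sum_{v=1}^tx_{t+v}=w+2t\bar x_{2t}-t\bar x_t .
\]
Combining these three estimates and dividing by $2t$, we arrive at
\begin{equation}\label{eq:doubling}
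\bar x_t\le\bar x_{2t}+\frac14\log t+\frac14\log(1+2w)+\frac12\log M+\frac w{2t}.
\end{equation}

Choose $T\le N$ with $x_T=\log E_n^*$ and let $I=\lfloor\log_2T\rfloor$. For $t=2^i$ we have $w=\ord((i+1)^2)$. Summing \eqref{eq:doubling} over $0\le i<I$ gives
\[
x_1\le\bar x_{2^I}+\frac{\log2}8I^2+\ord\big(I\log(I+1)\big).
\]
Since $\sum_{2^I<t\le T}1/(t-1)\le1$, the inequalities \eqref{eq:wilkinson} give $\bar x_{2^I}\le\bar x_T+b_T\le x_T+2b_T$. As $I\le\log_2(n+1)$, we conclude that $\log(E_n/E_n^*)\le\log\Gamma(n)+\ord(\log n\log\log n)$.\qed

\section{Proof of Theorem \ref{th:matrices}}\label{app:lower}
We show that doubling the order multiplies the growth by almost $n^{1/4}$, which matches \eqref{eq:doubling}. As in \cite{SU}, a randomly generated leading block with large pivots keeps the matrix completely pivoted. Our leading block reduces to a large multiple of the identity after only $o(n)$ steps.

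Let $n_*$ be a large constant. For $n\le n_*$ take $B_n=\Id$. For $n>n_*$ set
\[
m=\Big\lfloor\frac{n-n^{9/10}}2\Big\rfloor,\qquad h=n-2m\asymp n^{9/10},\qquad\rho=(m/2)^{1/4},\qquad\ell=3\sqrt{\log n}.
\]
We use Hoeffding's inequality: for independent random signs $\xi_t$, the probability that $|\sum c_t\xi_t|>y\|c\|_2$ is at most $2e^{-y^2/2}$. For $y=\ell$ this is $2n^{-9/2}$, which allows a union bound over $\ord(n^3)$ events.

\paragraph{Step 1: from entries of size $1$ to $\rho\,\Id_m$.}
Let $a=n^{-3/5}$ and define $b>0$ by $(1+ab)^h=\rho$, so that $b=\ord(n^{-3/10}\log n)$. Let $\Xi=(\xi_{ti})_{0\le t,i<h+m}$ have independent random signs in the positions $t<\min\{i,h\}$, and zeros elsewhere. Put
\[
W=(\Id-a\Xi^T)\,\diag(\pi_t)\,(\Id+b\,\Xi),\qquad\pi_t=(1+ab)^{\min\{t,h\}}.
\]
This is a triangular factorization of $W$, so the Schur complement after $k\le h$ steps has entries
\[
W^{(k)}_{il}=\sum_{t\ge k}\pi_t(\delta_{ti}-a\xi_{ti})(\delta_{tl}+b\xi_{tl}),\qquad i,l\ge k.
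\]
Since $ab\,\pi_t=\pi_{t+1}-\pi_t$ for $t<h$, all its diagonal entries are equal:
\[
W^{(k)}_{ii}=\pi_i-ab\sum_{k\le t<\min\{i,h\}}\pi_t=\pi_k\ge1 .
\]
For $i\ne l$, the products $\xi_{ti}\xi_{tl}$ with $t<\min\{i,l,h\}$ are independent signs. Hence, with probability $1-o(1)$, for all $k\le h$ and $i\ne l$,
\[
|W^{(k)}_{il}|\le\rho\,(a+b+ab\,\ell\sqrt h)=\ord(n^{-1/20}\log n)<1 .
\]
With probability $1-o(1)$ we also have $\|\Xi\|_2\le8\sqrt n$. To see this, apply Hoeffding's inequality with $y=4\sqrt n$ to $u^T\Xi v$, for $u,v$ in a $\frac14$-net of the unit sphere with at most $9^n$ points.

Fix $\Xi$ with both properties. Then $W$ has entries in $[-1,1]$, its first $h$ pivots $\pi_0=1,\dots,\pi_{h-1}$ are entries of largest modulus, and $W^{(h)}=\rho\,\Id_m$. Moreover $a\|\Xi\|_2\le1/2$, so $\|(\Id-a\Xi^T)^{-1}\|_2\le2$.

\paragraph{Step 2: from $\rho\,\Id_m$ to a multiple of $B_m$.}
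The Hartley matrix $Q_0$, with entries $m^{-1/2}(\cos+\sin)(2\pi uv/m)$ for $0\le u,v<m$, is orthogonal, and its entries are at most $\sqrt{2/m}=\rho^{-2}$ in modulus. Let $Q=\Delta Q_0$, where $\Delta$ is diagonal with independent random signs. Then
\[
(Q^TB_m)_{il}=\sum_t(Q_0)_{ti}(B_m)_{tl}\Delta_{tt},\qquad
|(QP_kQ^TB_m)_{il}|=\Big|\sum_t(Q_0P_kQ_0^T)_{it}(B_m)_{tl}\Delta_{tt}\Big| .
\]
The entries of $B_m$ lie in $[-1,1]$, so in both sums the coefficients have Euclidean norm at most one. We can therefore fix $\Delta$ so that all these entries, for all $k\le m$, are at most $\ell$ in modulus. The matrices $X=\ell^{-1}Q^TB_m$ and $Y=-\rho^2Q$ then have entries in $[-1,1]$. Define
\[
B_n=\begin{pmatrix}W&\widetilde X\\ \widetilde Y&0\end{pmatrix},\qquad
\widetilde X=\begin{pmatrix}0_{h\times m}\\X\end{pmatrix},\qquad\widetilde Y=\begin{pmatrix}0_{m\times h}&Y\end{pmatrix}.
\]
The first $h$ elimination steps act only on $W$. By step 1 they obey complete pivoting, and they leave
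\[
\begin{pmatrix}\rho\,\Id_m&X\\Y&0\end{pmatrix}.
\]
The next $m$ steps have pivot $\rho$ and modify only the lower right block. After $k$ of them this block is $-\rho^{-1}YP_kX=(\rho/\ell)\,QP_kQ^TB_m$, whose entries are at most $\rho$ in modulus. So these steps also obey complete pivoting, and they leave $(\rho/\ell)B_m$.

Since $\rho\ge\ell$ for $n>n_*$, it follows by induction that $B_n$ is completely pivoted with all pivots at least $1$. Its last pivot is $\rho/\ell$ times that of $B_m$. Finally
\[
\mathcal L_n=\begin{pmatrix}\Id-a\Xi^T&0\\ \rho^{-1}\widetilde Y&\mathcal L_m\end{pmatrix},\qquad\text{so that}\qquad
\|\mathcal L_n^{-1}\|_2\le2+(2\rho+1)\|\mathcal L_m^{-1}\|_2\le5\rho\,\|\mathcal L_m^{-1}\|_2 .
\]

\paragraph{Step 3: iteration.}
Let $n=n_0>n_1>\dots>n_I$ be the successive orders, stopped when $n_I\le n_*$, and let $\rho_i$, $\ell_i$ be the corresponding parameters. We have $n_{i+1}=\frac12n_i(1-\ord(n_i^{-1/10}))$ and $\sum_in_i^{-1/10}=\ord(1)$. Hence $n_i\asymp2^{-i}n$ and $I=\log_2n+\ord(1)$. Consequently
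\[
\sum_{i<I}\log\rho_i=\frac14\sum_{i<I}(\log n-i\log2)+\ord(I)=\log\Gamma(n)+\ord(\log n),
\]
while $\sum_{i<I}\log\ell_i=\ord(\log n\log\log n)$. The last pivot of $B_n$ equals $\prod_{i<I}(\rho_i/\ell_i)$, and $\|\mathcal L_n^{-1}\|_2\le\prod_{i<I}(5\rho_i)$. Both bounds of the theorem follow.\qed

\end{document}
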